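\documentclass[12pt]{article}

\usepackage[colorlinks=true, pdfstartview=FitV, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{amssymb,amsmath}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\Ad{{\mathbb A}}
\def\Hy{{\mathbb H}}
\def\cB{{\mathcal B}}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\disc}{disc}

\title{Arithmetic invariant theory and\\ pointless curves of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\tableofcontents

\section{Introduction}

Let $f(x)=f_0x^n+f_1x^{n-1}+\cdots+f_n$ be an integer polynomial of degree $n\geq 3$, and let $H(f)=\max|f_i|$ be its height. In a family of curves of genus at least $2$ parametrized by $f$, one expects that $100\%$ of the members have no rational points beyond those which the family forces on them (cf.\ \cite{PV}, \cite{St}).

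Strong evidence for this comes from arithmetic invariant theory. Bhargava and Gross \cite{BG1} related the $2$-descent on the curve $y^2=f(x)$, for $f$ monic of odd degree, to orbits of pencils of quadrics. They counted the integral orbits in \cite{BG2}, and Poonen and Stoll \cite{PS2} deduced that most of these curves have a single rational point. Bhargava \cite{B} proved that most curves $y^2=f(x)$ of even degree have no rational point; see also \cite{BGW} and \cite{Sw}. In these theorems ``most'' means a proportion which tends to $1$ with the genus. For a fixed genus, the average number of orbits is a positive constant, and a positive proportion of the curves is left undecided.

As an example of what can be proved in a fixed genus, take the curves of genus $7$ with equation
$$y^4=f_0x^6+f_1x^5+\cdots+f_6.$$
A positive proportion of them have points over $\R$ and over every $\Q_p$. We will see that $100\%$ of them have no point over $\Q$.

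In this paper, we prove the expected statement for two infinite series of families:
\begin{itemize}
\item the superelliptic curves $y^m=f(x)$ which have more than one point above $x=\infty$, with even ramification index there; and
\item the hyperelliptic curves $y^2=f(x^2)$, which have an extra involution.
\end{itemize}
By a curve we always mean the smooth projective model. All $n+1$ coefficients of $f$ vary freely, no bound is placed on the height of the rational points, and no conjecture is assumed. In the following statements, $\delta$ is a positive constant depending only on $n$.

\begin{theorem}\label{super}
Let $n\geq3$, and suppose that $\gcd(m,n)>1$ and that $m/\gcd(m,n)$ is even. The number of separable $f\in\Z[x]$ of degree $n$ and height at most $X$ for which the curve $y^m=f(x)$ has a rational point is $O(X^{n+1}/(\log X)^\delta)$.
\end{theorem}

One may take $m=2n$ for every $n\geq3$, or $m=4$ for every $n\equiv2\pmod 4$ with $n\geq 6$. So almost no polynomial of degree $n$ takes a $2n^{\rm th}$ power value on $\Q$. The hypothesis $\gcd(m,n)>1$ is necessary, as otherwise the point at infinity is rational.

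\begin{theorem}\label{bi}
Let $n\geq3$. The number of separable $f\in\Z[x]$ of degree $n$ and height at most $X$ for which the curve $y^2=f(x^2)$ has a rational point is $O(X^{n+1}/(\log X)^\delta)$.
\end{theorem}

The general curve here has genus $n-1$, so every genus $\geq2$ occurs. For $n=3$ we obtain the family $y^2=ax^6+bx^4+cx^2+d$, which contains every curve of genus $2$ that is bielliptic over $\Q$.

\begin{corollary}\label{hasse}
In each family of Theorems~$\ref{super}$ and~$\ref{bi}$, a positive proportion of the curves have points over every completion of $\Q$, and $100\%$ of these violate the Hasse principle.
\end{corollary}

To our knowledge, the earlier unconditional results of density one in a fixed genus concern twists or covers of a fixed curve, or families in which almost every member already lacks a local point. We do not settle the general hyperelliptic family, nor any case where $m/\gcd(m,n)$ is odd.

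Both theorems follow from one statement about denominators on the curve $y^2=f(x)$. Write $f(x,z)=z^nf(x/z)$. We call a pair $(x_0,z_0)$ of coprime integers with $z_0>0$ {\it admissible} for $f$ if $f(x_0/z_0)$ is a square in $\Q$, and if $p^2$ divides $f(x_0,z_0)$ for each prime $p$ with $v_p(z_0)$ odd. The second condition is empty when $z_0$ is a square.

\begin{theorem}\label{main}
Let $n\geq3$. The number of $f\in\Z[x]$ of degree $n$ and height at most $X$ which have an admissible pair is $O(X^{n+1}/(\log X)^\delta)$.
\end{theorem}

The saving comes from the primes dividing the leading coefficient $f_0$. An admissible pair gives an orbit of $\SL_n(\Z)$ on pairs $(A,B)$ of symmetric matrices, together with a divisor $e$ of $f_0$, the squarefree part of $z_0$ (\S\S2--3). Let $\omega$ denote the number of distinct prime factors. There are $2^{\omega(f_0)}$ possible values of $e$, and the mass formula shows that each accounts for a share of about $2^{-\omega(f_0)}$ of an orbit, on average (\S5). So far these factors cancel. But at each prime dividing $e$, the reduction of $(A,B)$ has to satisfy a condition whose probability is bounded away from $1$ (\S4). The average number of orbits is therefore exponentially small in $\omega(f_0)$, and $\omega(f_0)$ tends to infinity for almost all $f$. When $n$ is odd, the matrix $B$ has a denominator which can be as large as $X$, and we need a bound in the cusp which is uniform in this denominator (\S6). The proofs are completed in \S7.

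The passage from a rational point to an integral pencil is due to Bhargava \cite{B}, building on Wood \cite{W}; Lemma~\ref{pencil} is a variant of his construction. Pencils with a condition of rank one modulo the leading coefficient were used by Bhargava, Shankar, and Swaminathan \cite{BSS}, and the prime factors of a fixed leading coefficient improve the bounds in Swaminathan's work \cite{Sw}. A similar imbalance of local factors governs the Tamagawa ratios of Klagsbrun and Lemke Oliver \cite{KL}. We will not need to quote any counting theorem from these papers.

\section{Pencils of quadrics}

For a symmetric matrix $M$ of size $r$, we put $\disc M=(-1)^{\lfloor r/2\rfloor}\det M$. Let $k$ be a field with char$(k)\neq2$, and let $\Hy$ denote the hyperbolic plane. If $M$ is a symmetric matrix of corank one over $k$, we write
$$\lambda(M)\in k^*/k^{*2}$$
for the discriminant of the non-degenerate form which $M$ induces modulo its radical. For example, $\lambda(\Hy^{r}\perp\langle a,0\rangle)=a$ and $\lambda(\Hy^r\perp\langle0\rangle)=1$.

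\begin{lemma}\label{pencil}
Let $F$ be an integral binary form of degree $2r\geq4$, and let $x_0,z_0$ be coprime integers such that $F(x_0,z_0)$ is a square. Put $\ell=z_0x-x_0z$. There is a symmetric matrix $M$ of size $2r$, whose entries are integral linear forms in $x$ and $z$, such that $\disc M=F$ and
\begin{equation}\label{witt}
M(x,z)\;\cong\;\Hy^{r-1}\perp\langle\,\ell(x,z),\,-\ell(x,z)F(x,z)\,\rangle
\end{equation}
over every field $k$ with {\rm char}$(k)\neq2$, at every $(x,z)\in k^2$ where $\ell(x,z)\neq0$.
\end{lemma}

\begin{proof}
Since $x_0$ and $z_0$ are coprime, there is an integral form $a$ of degree $r$ with $a(x_0,z_0)^2=F(x_0,z_0)$. By Gauss's lemma $a^2-F=\ell h$, where $h$ is integral of degree $2r-1$. Let $u$ be the column vector with entries $u_i=x^{r-i}z^{i-1}$, for $1\leq i\leq r$. Working one monomial at a time, we may write $a=\sum a_iu_i$ and $h=\sum h_iu_i^2$ with integral linear forms $a_i$ and $h_i$. Let $P$ be the $(r-1)\times r$ matrix with $P_{ii}=z$, $P_{i,i+1}=-x$, and all other entries zero. We take
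$$M=\begin{pmatrix}0&P&0\\ P^t&{\rm diag}(h_i)&(a_i)\\ 0&(a_i)^t&\ell\end{pmatrix}.$$

At any $(x,z)\neq(0,0)$, the matrix $P$ has rank $r-1$ and its kernel is spanned by $u$. The first $r-1$ basis vectors therefore span an isotropic subspace $I$ which meets the radical trivially. The quotient $I^\perp/I$ is spanned by $u$ and the last basis vector, so
$$M(x,z)\cong\Hy^{r-1}\perp\begin{pmatrix}h&a\\a&\ell\end{pmatrix}.$$
Completing the square gives (\ref{witt}). To compute the determinant, put $z=1$ and replace the last basis vector of the middle block by $u$. This change has determinant $1$, and turns $P$ into a unipotent matrix followed by a column of zeros. Hence $\det M=(-1)^{r-1}(h\ell-a^2)=(-1)^rF$.
\end{proof}

\section{The orbit of an admissible pair}

We now fix $n\geq3$ and put $\nu=\lfloor n/2\rfloor$ and $N=n(n+1)/2$. Let $S$ be the space of symmetric matrices of size $n$, which has dimension $N$. The group $G=\SL_n$ acts on $S$ by $g\cdot A=gAg^t$, and acts diagonally on pairs $(A,B)$.

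Let $p_0$ be a sufficiently large constant depending only on $n$. Let $X$ be large, and let $R$ be a parameter with $p_0\leq R\leq\log X$. At the end $R$ will be a small power of $\log X$.

We first set aside some polynomials. Let $q=q(f)$ be the largest positive divisor of $f_0$ composed of primes $p$ such that $p\leq p_0$, or $p^2\mid f_0$, or $p\mid f_1$. We say that $f$ is {\it good} if
\begin{itemize}
\item[(a)] $f$ is irreducible over $\Q$, and $H(f)\leq X$, $|f_0|\geq X/R$, and $q\leq R$; and
\item[(b)] there is a prime $p>R$ dividing $f_0$ such that $-f_1$ is a quadratic non-residue modulo $p$, and the reduction of $f$, which has degree $n-1$, is separable and has a root in $\F_p$.
\end{itemize}

\begin{lemma}\label{good}
For some $\eta>0$ depending only on $n$, the proportion of polynomials of height at most $X$ which are not good is $O(R^{-1/4}+(\log X)^{-\eta})$.
\end{lemma}

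\begin{proof}
If $q>R$, then either the squarefull part of $f_0$ or $\gcd(f_0,f_1)$ is $\gg R^{1/2}$. This occurs for a proportion $O(R^{-1/4})$. The other conditions in (a) fail for a proportion $O(1/R)$. The condition on $p$ in (b) defines a set of residue classes modulo $p$ of density at least $2\eta/p$, for some $\eta>0$. The large sieve \cite[Ch.\ 12]{Se}, applied with the primes $R<p\leq X^{1/2}$, shows that (b) fails for a proportion $O((\log R/\log X)^{2\eta})$.
\end{proof}

Let $f$ be good and let $(x_0,z_0)$ be admissible for $f$. Let $e$ be the product of the primes $p$ with $v_p(z_0)$ odd. Each of these divides both $z_0$ and $f(x_0,z_0)$, so $e$ divides $f_0$. We write $\ell(\theta)=z_0\theta-x_0$.

When $n$ is even, we apply Lemma~\ref{pencil} to $F=f(x,z)$ and write $M=Ax-Bz$. We put $c=1$ and $d=f_0$. Evaluating (\ref{witt}) at $(1,0)$ gives an isometry over $\Q$:
\begin{equation}\label{evenA}
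A\cong\Hy^{\nu-1}\perp\langle e,-ed\rangle.
\end{equation}

When $n$ is odd, we apply Lemma~\ref{pencil} to $F=zf(x,z)$. Now $M(1,0)\cong\Hy^\nu\perp\langle e,0\rangle$. In a basis of $\Z^{n+1}$ whose last vector spans the radical of $M(1,0)$, we have
$$M=\begin{pmatrix}Ax-B_0z&-bz\\-b^tz&-cz\end{pmatrix}$$
with $A,B_0\in S(\Z)$, $b\in\Z^n$, and $c\in\Z$. Put $d=\disc A$. The coefficient of $x^nz$ in $\disc M$ is $cd$, so $cd=f_0\neq0$. We define $B=B_0-bb^t/c$. Then $M$ is equivalent over $\Z[1/c]$ to $(Ax-Bz)\perp\langle-cz\rangle$, by a change of basis of determinant $1$, and over $\Q$ we have
\begin{equation}\label{oddA}
A\cong\Hy^{\nu}\perp\langle e\rangle,\qquad d\in e\,\Q^{*2}.
\end{equation}

In both cases $f_0=cd$, the integer $e$ divides $d=\disc A$, and
\begin{equation}\label{inv}
f(x)=c\cdot\disc(Ax-B).
\end{equation}
Let $\theta$ be a root of $f$ in a field where $2c\neq0$ and $\ell(\theta)\neq0$. By (\ref{witt}), the matrix $A\theta-B$ has corank one, and
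\begin{equation}\label{lam}
\lambda(A\theta-B)=\begin{cases}\ell(\theta)&\mbox{if $n$ is even,}\\-c\,\ell(\theta)&\mbox{if $n$ is odd.}\end{cases}
\end{equation}

This formula restricts the reduction of $(A,B)$ at the primes dividing $e$. Let $p\nmid 2c$, let $(A,B)$ be any pair over $\F_p$, and let $\varphi_1$ be the coefficient of $x^{n-1}$ in $\varphi=c\cdot\disc(Ax-B)$. We say that the pair is {\it special} if there is a class $u\in\F_p^*/\F_p^{*2}$ such that
\begin{itemize}
\item at every root $\theta\in\F_p$ of $\varphi$, the matrix $A\theta-B$ has corank one and $\lambda(A\theta-B)=u$; and
\item if $n$ is odd, then $-\varphi_1$ lies in the class $u$.
\end{itemize}
This property is invariant under $\GL_n(\F_p)$.

\begin{lemma}\label{special}
The pair $(A,B)$ constructed above is special modulo each prime $p$ with $p\mid e$ and $p\nmid q$.
\end{lemma}

\begin{proof}
We have $v_p(f_0)=1$ and $p\mid d$, so $p\nmid 2c$. For every $\theta\in\F_p$ we have $\ell(\theta)=-x_0\neq0$. When $n$ is even, the lemma follows from (\ref{lam}).

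Assume that $n$ is odd. Since $p\mid z_0$ and $p^2\mid f(x_0,z_0)$, we have $f_0x_0+f_1z_0\equiv0\pmod{p^2}$. Hence $v_p(z_0)=1$, and on dividing by $d$ we find
\begin{equation}\label{cong}
-c\,\ell(\theta)\equiv cx_0\equiv-f_1\cdot(z_0/d)\pmod p.
\end{equation}
By (\ref{oddA}), $z_0/d$ is the square of a $p$-adic unit. So we may take $u=-f_1$.
\end{proof}

Next we show that our orbit is never the analogue of the distinguished orbit of \cite{BG1}.

\begin{lemma}\label{dist}
The forms $A$ and $B$ have no common isotropic subspace of dimension $\nu$ over $\Q$.
\end{lemma}

\begin{proof}
Suppose that $I$ is such a subspace. If $n$ is even, then $f$ is a constant times a square, which is false. So assume that $n$ is odd.

Let $\theta$ be a root of $f$ in a field $k$ containing $\Q$, and let $v$ span the radical of $A\theta-B$. The derivative of $\det(Ax-B)$ at $\theta$ is a multiple of $v^tAv$. Since $f$ is separable, $v$ does not lie in $I\otimes k$. Hence the quotient by the radical is hyperbolic. As $f$ is irreducible we have $\ell(\theta)\neq0$, and (\ref{lam}) shows that $-c\,\ell(\theta)$ is a square in $k$.

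Now take the prime $p$ in (b). As $p>q$, we have $v_p(f_0)=1$. The $n-1\geq2$ roots of $f$ modulo $p$ lift to integral roots in an unramified extension of $\Q_p$. At one of them at least, $\ell(\theta)$ is a unit. Therefore $v_p(c)$ is even, so $v_p(d)=1$ and $p\mid e$. One of the lifted roots lies in $\Z_p$, and (\ref{cong}) at that root shows that $-f_1$ is a square modulo $p$. This contradicts (b).
\end{proof}

For integers $1\leq q\leq R$ and $0<|c|\leq X$, let $c'$ be the largest positive divisor of $c$ which is prime to $q$. We will only consider those $(c,q)$ for which $c'$ is squarefree, has no prime factor $\leq p_0$, and satisfies $|c|\leq Rc'$. When $n$ is even we also require that $c=1$. Let $V(c,q)$ be the set of pairs $(A,B)\in S(\Z)\times S(\Q)$ such that
\begin{itemize}
\item $B\in-bb^t/c+S(\Z)$ for some $b\in\Z^n$ which is non-zero modulo every prime dividing $c'$;
\item $\det(Ax-B)$ is separable of degree $n$; and
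\item $A$ and $B$ have no common isotropic subspace of dimension $\nu$ over $\Q$.
\end{itemize}
This set is stable under $G(\Z)$. Our pair satisfies the first condition: if $p$ divided both $c'$ and $b$, then $B$ would be $p$-integral, and $p$ would divide $f_1$ by (\ref{inv}). We have proved the following.

\begin{prop}\label{orbit}
Let $f$ be good and have an admissible pair, and put $q=q(f)$. Then there are a factorization $f_0=cd$, a positive squarefree divisor $e$ of $d$, and a $G(\Z)$-orbit in $V(c,q)$ whose elements satisfy $(\ref{inv})$, satisfy $(\ref{evenA})$ or $(\ref{oddA})$ according to the parity of $n$, and are special modulo every prime which divides $e$ but not $q$.
\end{prop}

\section{Finite fields}

\begin{prop}\label{finite}
There is a constant $0<\kappa<1$, depending only on $n$, with the following property. If $p>p_0$ does not divide $c$, and $A\in S(\F_p)$ has corank one, then $(A,B)$ is special for at most $\kappa p^N$ matrices $B\in S(\F_p)$.
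\end{prop}

\begin{proof}
Put $r=n-1$. We may assume that $A=A'\perp\langle0\rangle$, with $A'$ non-degenerate of size $r$. If $B_{nn}=\beta\neq0$, we can add multiples of the last basis vector to the others so as to bring $B$ to the form $B'\perp\langle\beta\rangle$. This does not change $A$, and each $(B',\beta)$ arises from $p^r$ matrices $B$. It therefore suffices to fix $\beta$, and to find $\gg p^{r(r+1)/2}$ matrices $B'$ for which the pair is not special.

Choose distinct elements $\theta_1,\ldots,\theta_r$ of $\F_p$, in $\gg p^r$ ways. Choose an ordered decomposition of $\F_p^r$ into lines which are orthogonal for $A'$, so that $A'=\langle a_1,\ldots,a_r\rangle$, and put $B'=\langle a_1\theta_1,\ldots,a_r\theta_r\rangle$. The roots of $\varphi$ are the $\theta_i$. With signs that depend only on $n$, we have
$$\varphi_1=\pm c\beta\det A',\qquad\lambda(A\theta_i-B)=\pm\beta\det A'\cdot a_i\prod_{j\neq i}(\theta_i-\theta_j).$$
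If $n$ is odd, one of the two square classes for $a_1$ makes $\lambda(A\theta_1-B)\neq-\varphi_1$. If $n$ is even, then for each $a_1$, one of the two classes for $a_2$ makes $\lambda(A\theta_1-B)\neq\lambda(A\theta_2-B)$.

A non-degenerate space of dimension $s\geq2$ contains $\gg p^{s-1}$ anisotropic lines of each square class. We have $r\geq2$ in the first case and $r\geq3$ in the second. So by choosing the lines in turn we find $\gg p^{r(r-1)/2}$ decompositions for which the pair is not special. Each $B'$ is obtained at most $r!$ times, as the lines are the eigenspaces of $A'^{-1}B'$.
\end{proof}

\section{Quadratic forms with a given discriminant}

From now on, $U\lesssim V$ means that $U\leq R^CV$ for a constant $C$ depending only on $n$.

A {\it shape} is a sequence $t$ of positive real numbers $t_1\leq\cdots\leq t_n$ with product $1$, such that each ratio $t_{i+1}/t_i$ is a power of $2$. We also view $t$ as a diagonal element of $G(\R)$. We put
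$$\tau=t_n/t_1,\qquad D(t)=\prod_{i<j}t_j/t_i,\qquad\cB(t,Y)=\{A\in S(\R):|A_{ij}|\leq Yt_it_j\}.$$
There are at most $(j+1)^n$ shapes with $\tau=2^j$. Note that $t_1\geq1/\tau$ and that $\prod_{i\leq j}t_it_j=1$.

\begin{prop}\label{mass}
Let $q\leq R$, and let $d$ be the product of a divisor of $q$ and a squarefree integer prime to $2q$. The number of $A\in S(\Z)\cap\cB(t,Y)$ which have $\disc A=d$ and lie in a given isometry class over $\Q$ is
$$\lesssim D(t)\,\frac{Y^N}{|d|}\,\prod_{p\mid d}\frac{1+1/p}{2}.$$
\end{prop}

\begin{proof}
Let $A_0$ be one of these matrices, and let $\mathcal N$ be their number. An isometry between two of them has determinant $\pm1$, and can be composed with a reflection. So they all lie in the orbit $G(\Q)\cdot A_0$.

Let $\Ad$ be the ring of adeles of $\Q$, and let $\phi$ be the characteristic function of $\cB(1,2Y)\times S(\widehat\Z)$. On $G(\Ad)/G(\Q)$, consider the function
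$$\Theta(g)=\sum_{A\in G(\Q)\cdot A_0}\phi(g\cdot A).$$
Fix a compact neighborhood $U$ of $1$ in $G(\R)$ with $U\cdot\cB(1,1)\subset\cB(1,2)$. Then $\Theta\geq\mathcal N$ on the set $Ut^{-1}\times G(\widehat\Z)$, whose volume is independent of $t$. Two points of this set with the same image modulo $G(\Q)$ differ by an element $\gamma\in G(\Z)$ with $|\gamma_{ij}|\ll t_i/t_j$. There are $O(D(t))$ such elements. Hence
$$\mathcal N\ll D(t)\int_{G(\Ad)/G(\Q)}\Theta(g)\,dg,$$
where $dg$ is the Tamagawa measure.

The hypersurface $\disc A=d$ is the homogeneous space $G/\SO(A_0)$. It carries the invariant gauge form obtained by dividing the standard volume form on $S$ by the differential of $\disc$. Since $n\geq3$, the group $\SO(A_0)$ is semi-simple, and its Tamagawa number is $2$ \cite{We}. Unfolding the sum, we find that the integral of $\Theta$ is twice the integral of $\phi$ over $G(\Ad)\cdot A_0$, for the measure of this gauge form. So it is at most $2\mu_\infty\prod_p\mu_p$, where $\mu_\infty$ is the volume of the part of the hypersurface in $\cB(1,2Y)$, and $\mu_p$ is the volume of $S(\Z_p)\cap G(\Q_p)\cdot A_0$. There are four kinds of places.

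At the real place, scaling by a number in $[1,2]$ does not decrease the volume, and maps $\cB(1,2Y)$ into $\cB(1,4Y)$. Integrating over the discriminants between $d$ and $2^nd$, we get $\mu_\infty\ll Y^N/|d|$.

Suppose that $p\mid2q$. By the action of $\GL_n(\Z_p)$, the fibers of $\disc$ on $S(\Z_p)$ over the points of $d\,\Z_p^{*2}$ all have the same volume. This set of discriminants has measure at least $|d|_p/8$, so $\mu_p\leq8/|d|_p$. The product of these factors is $\lesssim1$.

Suppose that $p\nmid2qd$. The hypersurface is smooth modulo $p$, so
$$\mu_p\leq p^{1-N}\,\#\SL_n(\F_p)/\#\SO(A_0)(\F_p)=1+O(p^{-2}).$$

Finally, suppose that $p\mid d$ and $p\nmid2q$, so that $v_p(d)=1$. Each $A$ in $S(\Z_p)\cap G(\Q_p)\cdot A_0$ reduces to a matrix of corank one, which is a smooth point of the hypersurface. The non-degenerate part of the reduction is the first residue form of $A$, which is an invariant of its class over $\Q_p$ \cite[Ch.\ IV]{MH}. Hence $\lambda(A\bmod p)=\lambda(A_0\bmod p)$. There are $(p^n-1)/(p-1)$ choices for the radical, and at most $p^{N-n}(1-1/p)$ non-degenerate forms on the quotient. The proportion of these forms with a given discriminant in $\F_p^*/\F_p^{*2}$ is $1/2$ when $n$ is even, and $(1\pm p^{-\nu})/2$ when $n$ is odd. Thus $\mu_p\leq(1+1/p)/2$.
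\end{proof}

\section{Integral orbits}

Fix $(c,q)$ as in \S3, and put $T=(X/|c|)^{1/n}\geq1$. We will make frequent use of the identity
\begin{equation}\label{volume}
|c|^n\,T^{2N}=X^{n+1}/|c|.
\end{equation}
Put $\cB_t=\cB(t,KRT)$, where $K$ is a large constant depending only on $n$. We say that a $G(\Z)$-orbit in $V(c,q)$ {\it has shape $t$} if it contains at least $D(t)$ points of $\cB_t\times\cB_t$. An orbit may have several shapes.

\begin{lemma}\label{reduce}
Every orbit given by Proposition~$\ref{orbit}$ has a shape.
\end{lemma}

\begin{proof}
The operator $A^{-1}B$ is self-adjoint for $A$. Its eigenvalues $\theta$ are the roots of $f$, so they are distinct and satisfy $|\theta|\leq R+1$. Hence $\R^n$ is an orthogonal sum of lines, on which the two quadratic forms are $\pm(u^2,\theta u^2)$, and of planes isomorphic to $\mathbb C$, on which they are $({\rm Re}\,u^2,{\rm Re}\,\theta u^2)$. In the resulting basis $\det A=\pm1$. Multiplying this basis by $|d|^{1/2n}$, we get a basis of covolume $1$ in which the entries of $A$ and $B$ are at most $(R+1)|d|^{1/n}\leq(R+1)T$.

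Give $\R^n$ the Euclidean structure in which this basis is orthonormal. By Minkowski's reduction theory, $\Z^n$ has a positively oriented basis whose vectors have lengths $\asymp t_i$, for some shape $t$. So the orbit contains a pair in $\cB(t,Y)^2$ with $Y\ll RT$.

Now apply to this pair the lower triangular unipotent matrices $\gamma\in G(\Z)$ with $|\gamma_{ij}|\leq t_i/t_j$. There are at least $D(t)$ of them, and the images lie in $\cB(t,n^2Y)^2$. The images are distinct, because an element of the stabilizer acts by a sign on each eigenline of $A^{-1}B$ over $\mathbb C$.
\end{proof}

The main result of this section bounds the number of orbits of each shape. It holds even when many sides of the box $\cB_t$ are very short.

\begin{prop}\label{cusp}
There is a constant $0<\rho<1$, depending only on $n$, such that the number of orbits of shape $t$ in $V(c,q)$ is
$$\lesssim\rho^{\omega(c)}\,\tau^{-1/4}\,X^{n+1}/|c|.$$
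\end{prop}

\begin{proof}
Write $c'=c_1\cdots c_n$, where $p\mid c_i$ if $b_i$ is the first coordinate of $b$ which is non-zero modulo $p$. We fix this factorization, put $w=\prod c_i^{\,i-1}$, and let $\mathcal N$ be the number of corresponding pairs in $V(c,q)\cap\cB_t^2$. We will prove the two bounds
\begin{eqnarray}
\mathcal N&\lesssim&2^{-\omega(c')}\,w^{-1}\,\tau^{4N}\,X^{n+1}/|c|,\label{first}\\
\mathcal N&\lesssim&D(t)\,\tau^{-1/2}\,X^{n+1}/|c|.\label{second}
\end{eqnarray}
These imply the proposition. Indeed, take their geometric mean with weights $\epsilon=1/(20N)$ and $1-\epsilon$, divide by $D(t)\geq1$, and sum over the factorizations of $c'$. The number of orbits is then
$$\lesssim\tau^{-1/4}\,\frac{X^{n+1}}{|c|}\,\prod_{p\mid c'}2^{-\epsilon}(1+np^{-\epsilon}).$$
If $p_0$ is large enough, each factor is at most $\rho=2^{-\epsilon/2}$. Also $2^{\omega(c)-\omega(c')}\leq R$.

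\vspace{.1in}
We first prove (\ref{first}). The class of $B$ modulo $S(\Z)$ depends only on $b$ modulo $c$, and is not affected by changing the sign of $b$ at one prime dividing $c'$. For $p\mid c_i$ there are at most $p^{n+1-i}/2$ choices for $\pm b$ modulo $p$. So the number of classes is $\lesssim2^{-\omega(c')}|c|^n/w$. Each class contributes $\lesssim\prod_{i\leq j}\max(1,Tt_it_j)^2\leq T^{2N}\tau^{4N}$ pairs. Now (\ref{first}) follows from (\ref{volume}).

\vspace{.1in}
To prove (\ref{second}), we choose $B$ one row at a time. Suppose that the rows before row $i$ are known, and let $j\geq i$ and $p\mid c_k$. If $k>i$, then $B_{ij}$ is $p$-integral. If $k<i$, then $B_{ij}$ is already determined modulo $\Z_p$, because $pB$ has rank one modulo $p$ and $pB_{kk}$ is a unit. Hence $B_{ij}$ lies in a single coset of $(c_ic/c')^{-1}\Z$, and there are $\lesssim\max(1,c_iTt_it_j)$ choices for it. There are $\lesssim\max(1,Tt_it_j)$ choices for $A_{ij}$.

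Write $x^+=\max(x,0)$, and put
$$s_i=\log t_i,\qquad x_{ij}=-\log(Tt_it_j),\qquad y_{ij}=x_{ij}^+.$$
Then $x_{ij}$ is symmetric, and is non-increasing in each index. Since $\prod c_i^{\,n+1-i}\leq|c|^n/w$, our count gives
$$\mathcal N\lesssim\frac{X^{n+1}}{|c|}\cdot\frac{\exp E}{w},\qquad E=\sum_{i\leq j}\bigl(y_{ij}+(x_{ij}-\log c_i)^+\bigr).$$
Let us write $u\preceq v$ when $u\leq v+O(\log R)$. We may assume that $\mathcal N>0$, and must show that
\begin{equation}\label{goal}
E\preceq\log D(t)+\log w-\tfrac12\log\tau.
\end{equation}

Let $r$ be the least index with $c_r>1$, and put $r=n+1$ if $c'=1$. A non-zero entry of $A$, or of one of the first $r-1$ rows of $B$, has absolute value at least $1/R$. The existence of a pair therefore imposes the following conditions.
\begin{itemize}
\item[(i)] $x_{i,n+1-i}\preceq0$ for all $i$. Otherwise the upper left $i\times(n+1-i)$ block of $A$ is zero, and $\det A=0$.
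\item[(ii)] $x_{i,n-i}\preceq0$ if $i<r$ and $i\leq\nu$. Otherwise the upper left $i\times(n-i)$ block of $Ax-B$ is zero. Then $\det(Ax-B)$ is divisible by the square of the upper right $i\times i$ minor, which has degree $i$ because $\det A\neq0$.
\item[(iii)] $x_{\nu\nu}\preceq0$ if $r>\nu$. Otherwise the first $\nu$ basis vectors span a common isotropic subspace.
\item[(iv)] $x_{rr}\preceq\log c_r$ if $r\leq\nu$. Indeed, $B_{rr}$ is not an integer and lies in $(c_rc/c')^{-1}\Z$.
\end{itemize}

Put $\sigma_k=\sum_{j<k}(s_k-s_j)$ and $Y_i=\sum_{j=1}^ny_{ij}$. Then
$$\log D(t)=\sum_{k=1}^n\sigma_k,\qquad 2\sum_{i\leq j}y_{ij}=\sum_iY_i+\sum_iy_{ii}.$$
By (i) we have $x_{1n}\preceq0$. This gives $Y_n\preceq0$ and
\begin{equation}\label{diag}
y_{ii}\leq y_{i1}\preceq s_n-s_i.
\end{equation}
Suppose that $x_{ik}\preceq0$. Then $y_{ij}\preceq(s_k-s_j)^+$ for all $j$, so
\begin{equation}\label{row}
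Y_i\preceq\sigma_k.
\end{equation}
If also $k\geq\max(i,2)$, we may replace the bound $s_k-s_1$ for the term $y_{i1}$ by its average with the bound (\ref{diag}). Since $s_k\geq s_i$, this gives
\begin{equation}\label{row2}
Y_i\preceq\sigma_k+(s_n-s_i)-\tfrac12\log\tau.
\end{equation}

Assume first that $r>\nu$; this is always so when $n$ is even. By (ii) and symmetry, we may take $k=n-i$ for every $i<n$. We use (\ref{row2}) for $i=\nu$ and (\ref{row}) for the other rows. On the diagonal we use (\ref{diag}) for $i<\nu$, and (iii) for $i\geq\nu$. We obtain
$$E\leq\sum_iY_i+\sum_iy_{ii}\preceq\log D(t)-\sigma_n+\sum_{i\leq\nu}(s_n-s_i)-\tfrac12\log\tau.$$
The last sum is at most $\sigma_n$, so (\ref{goal}) holds.

Assume now that $r\leq\nu$, so that $n=2\nu+1$. By (iv), we have $(x_{rj}-\log c_r)^+\preceq0$ for $j\geq r$. Hence
$$E\preceq\sum_{i\neq r}Y_i+\sum_iy_{ii}+\sum_{j<r}y_{rj}.$$
For $i<r$, and for $n-r<i<n$, we take $k=n-i$, using (ii). For $r<i\leq n-r$ we take $k=n+1-i$, using (i). Each $k$ other than $r$ and $n$ then occurs exactly once. We use (\ref{row2}) for $i=k=\nu+1$, and (\ref{row}) for the other rows. On the diagonal we use (\ref{diag}) for $i\leq\nu$, and (i) for $i>\nu$. This gives
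$$\sum_{i\neq r}Y_i+\sum_iy_{ii}\preceq\log D(t)-\sigma_r-\sigma_n+\sum_{i\leq\nu+1}(s_n-s_i)-\tfrac12\log\tau,$$
and again the last sum is at most $\sigma_n$. Finally, (iv) gives
$$\sum_{j<r}y_{rj}\preceq(r-1)\log c_r+\sigma_r\leq\log w+\sigma_r.$$
Adding the two inequalities proves (\ref{goal}).
\end{proof}

\section{Rational points}

\subsection{Admissible pairs}

We now prove Theorem~\ref{main}. Put $L=\log X$. We will use the standard estimate
\begin{equation}\label{mult}
\sum_{k\leq X}h(k)\ll\frac{X}{\log X}\,\exp\Bigl(\sum_{p\leq X}\frac{h(p)}p\Bigr),
\end{equation}
which holds for any non-negative multiplicative function $h$ that is bounded on prime powers \cite[Ch.\ 0]{HT}.

By (\ref{inv}), the polynomial $f$ is determined by $c$ and the orbit of $(A,B)$. So it suffices to count the orbits in Proposition~\ref{orbit}, and by Lemma~\ref{reduce} we may do this one shape at a time. We may also fix $q$, at the cost of a factor $R$. We divide the count into three ranges.

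The first range is $\tau>L^8$. By Proposition~\ref{cusp}, its contribution is
$$\lesssim X^{n+1}\sum_{0<|c|\leq X}\frac1{|c|}\;\sum_{2^j>L^8}(j+1)^n2^{-j/4}\ll X^{n+1}L^{-1/2}.$$

The second range is $T<L^{32}$, that is, $XL^{-32n}<|c|\leq X$. This interval is covered by $O(\log L)$ dyadic intervals. We apply Proposition~\ref{cusp}, sum over all shapes, and use (\ref{mult}) with $h(k)=\rho^{\omega(k)}$. The contribution is $\lesssim X^{n+1}L^{\rho-1}\log L$.

In the remaining range $\tau\leq L^8\leq T^{1/4}$, so every side of $\cB_t$ has length at least $T^{1/2}$. There are $O((\log L)^{n+1})$ such shapes. We fix one of them, fix $f_0=cd$ and $e$, and count the pairs in $\cB_t^2$ which have the properties listed in Proposition~\ref{orbit}.

The rational class of $A$ is determined by $d$ and $e$. By Proposition~\ref{mass}, the number of choices for $A$ is
\begin{equation}\label{countA}
\lesssim D(t)\,\frac{T^N}{|d|}\,\prod_{p\mid d}\frac{1+1/p}2.
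\end{equation}
Fix $A$. As in the proof of (\ref{first}), the matrix $B$ lies in one of at most $|c|^n2^{-\omega(c')}$ classes modulo $S(\Z)$. Let $e'$ be the part of $e$ prime to $q$, and let $e''$ be the product of the $\lfloor\omega(e')/2n\rfloor$ smallest primes dividing $e'$. Since $e'\leq|d|\leq T^n$, we have $e''\leq T^{1/2}$. Each prime $p$ dividing $e''$ exceeds $p_0$, does not divide $c$, and divides $d$ exactly once. So Proposition~\ref{finite} applies at $p$. Within each class modulo $S(\Z)$, the matrix $B$ is thus confined to a proportion at most $\kappa^{\omega(e'')}$ of the classes modulo $e''S(\Z)$. As the sides of the box are at least $e''$, the number of choices for $B$ is
\begin{equation}\label{countB}
\lesssim|c|^n\,2^{-\omega(c)}\,T^N\,\kappa_1^{\omega(e)},\qquad\mbox{where }\kappa_1=\kappa^{1/2n}<1.
\end{equation}

We multiply (\ref{countA}) by (\ref{countB}) and divide by $D(t)$. By (\ref{volume}), we have $|c|^nT^{2N}/|d|=X^{n+1}/|f_0|\leq RX^n$. So the number of orbits is
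$$\lesssim X^n\,\kappa_1^{\omega(e)}\prod_{p\mid f_0}\frac{1+1/p}2.$$
Given $f_0$ and $e$, there are at most $R$ choices for $d$. Indeed, $d=f_0$ when $n$ is even, and $d/e$ is a square dividing $q$ when $n$ is odd. Summing over the squarefree divisors $e$ of $f_0$, and then over $f_0$ by means of (\ref{mult}), we obtain for each shape the bound
$$\lesssim X^n\sum_{0<|f_0|\leq X}\;\prod_{p\mid f_0}\frac{(1+1/p)(1+\kappa_1)}2\ll X^{n+1}L^{-(1-\kappa_1)/2}.$$

The three ranges together contain at most $R^CX^{n+1}L^{-\eta'}$ good polynomials, where $C\geq1$ and $0<\eta'<1$ depend only on $n$. We take $R=L^{\eta'/2C}$ and add the polynomials excluded in Lemma~\ref{good}. This proves Theorem~\ref{main}.

\subsection{The two families}

Let $m$ and $n$ be as in Theorem~\ref{super}, and put $k=\gcd(m,n)\geq2$. On the curve $y^m=f(x)$, the function $y^{m/k}/x^{n/k}$ has $k^{\rm th}$ power $f(x)/x^n$. So if there is a rational point above $x=\infty$, then $f_0$ is a $k^{\rm th}$ power. This happens for $O(X^{n+1/2})$ polynomials.

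Any other rational point gives a solution of $y^m=f(x_0/z_0)$, with $x_0$ and $z_0>0$ coprime. We claim that $(x_0,z_0)$ is admissible. This is clear if $y=0$, so assume that $y\neq0$. Since $m$ is even, $f(x_0/z_0)$ is a square. For every prime $p$ we have
$$v_p(f(x_0,z_0))\equiv n\,v_p(z_0)\pmod m.$$
Now $m/k$ is even and $n/k$ is odd. If $v_p(z_0)$ is odd, the right side is divisible by $k$ but not by $m$. The left side is then a positive multiple of $k$, so $p^2$ divides $f(x_0,z_0)$. Theorem~\ref{super} therefore follows from Theorem~\ref{main}.

On the curve $y^2=f(x^2)$, a rational point at infinity forces $f_0$ to be a square. A rational point with $x=u/v$ in lowest terms gives the admissible pair $(u^2,v^2)$. This proves Theorem~\ref{bi}.

\subsection{Local points}

To prove Corollary~\ref{hasse}, it remains to show that a positive proportion of the curves have points over every completion. We follow the argument of \cite[\S9]{PS1}; the case where $m$ divides $n$ is treated in \cite{BK}.

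Since $n\geq3$, the generic point of each of the irreducible hypersurfaces defined by $f_0$, by $f_n$, and by the discriminant of $f$ is a polynomial with a simple non-zero root. So the polynomials with no such root lie in a closed subscheme $Z$ of the affine space of coefficients, of codimension at least $2$. If $p$ is odd and the reduction of $f$ lies outside $Z$, the reduction of the affine curve is geometrically irreducible, by Eisenstein's criterion. When $p$ exceeds a constant $P$ depending on the family, Weil's bound gives a smooth point over $\F_p$, which lifts to $\Q_p$.

At the remaining places we ask that $f_n$ be positive and congruent to $1$ modulo a high power of each prime $p\leq P$. There is then a smooth local point with $x=0$. By Ekedahl's sieve \cite{E}, the density of the polynomials which satisfy these conditions, and avoid $Z$ modulo every $p>P$, is the product of the local densities. The factor at $p>P$ is $1-O(p^{-2})$, so the product is positive when $P$ is large. Together with Theorems~\ref{super} and~\ref{bi}, this proves the corollary.

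\end{document}
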